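\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\RCA}{\mathsf{RCA}_0}
\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\ATR}{\mathsf{ATR}_0}
\newcommand{\PCA}{\Pi^1_1\text{-}\mathsf{CA}_0}
\newcommand{\KPR}{\Pi_\omega\text{-}\mathsf{Ref}}
\newcommand{\NW}{\mathsf{NW}}
\newcommand{\NWL}{\mathsf{NWL}}
\newcommand{\STAB}{\mathsf{STAB}}
\newcommand{\bqo}{\mathsf{bqo}}
\newcommand{\wqo}{\mathsf{wqo}}
\newcommand{\res}{\mathord\upharpoonright}
\newcommand{\tri}{\vartriangleleft}
\newcommand{\simu}{\trianglelefteq}

\title{Infinite trees and stable ordinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

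\begin{document}

\begin{abstract}
Nash-Williams introduced better quasi orders in order to prove that the infinite trees are well quasi ordered by topological embeddability. We show that this theorem is exceptionally strong. Even for trees of maximal degree six, it is unprovable in Kripke-Platek set theory with full first-order reflection, and hence in $\PCA$ and in $\Delta^1_2\text{-}\mathsf{CA}+\mathsf{BI}$. For Laver's version with labels from a better quasi order, we determine the precise strength. Over $\ATR$, it holds if and only if every real $Z$ and every countable ordinal $\alpha\geq\omega$ admit an ordinal $\lambda>\alpha$ such that $L_\lambda(Z)$ is a $\Sigma_1$-elementary substructure of $L_{\lambda\cdot\alpha}(Z)$.
\end{abstract}

\maketitle

\section{Introduction}

Let us begin with the two theorems that we will analyse. A tree is a countable connected graph without cycles. An embedding of a tree $S$ into a tree $T$ is an injection $h$ on vertices that extends to an isomorphism between a subdivision of $S$ and a subgraph of $T$. If the vertices have labels in a quasi order, we also demand that the label of $v$ is at most that of $h(v)$. The following are due to C.~Nash-Williams~\cite{NW} and R.~Laver~\cite{Laver71}, respectively.
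\begin{alignat*}{2}
&(\NW)\quad&&\parbox[t]{.75\textwidth}{For any trees $T_0,T_1,\ldots$ there are $i<j$ such that $T_i$ embeds into $T_j$.}\\
&(\NWL)\quad&&\parbox[t]{.75\textwidth}{The same holds for trees with labels in any better quasi order.}
\end{alignat*}

To explain the second statement, we write $[V]^\omega$ for the collection of infinite subsets of $V\subseteq\N$. Sets of numbers are identified with their increasing enumerations, and $\sqsubseteq$ denotes the initial segment relation. By $X^-$ we mean the finite or infinite sequence $X$ without its first entry, and $X^{-n}$ results from $n$ iterations of this shift. A block with infinite base $V$ is a set $B$ of finite subsets of $V$ that contains exactly one initial segment of each $X\in[V]^\omega$. A function $B\to Q$ induces a map $F:[V]^\omega\to Q$, which is called an array. It is bad if $F(X)\not\leq_Q F(X^-)$ holds for all $X$. A quasi order without bad arrays is a better quasi order ($\bqo$). If there is no bad array on the block of singletons, it is a well quasi order ($\wqo$). Over $\ACA$, it makes no difference whether $\bqo$s are defined with blocks or with barriers~\cite{CMS}.

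A partial ranking of $Q$ is a well-founded partial order $\leq'$ that is contained in $\leq_Q$. We write $G<'F$ if the base of $G$ is contained in that of $F$ and $G(X)<'F(X)$ holds wherever $G$ is defined. The minimal bad array lemma provides a bad $F$ that admits no bad $G<'F$. Arguments of this type are at the heart of the classical proofs of $\NW$ and $\NWL$.

In reverse mathematics (see~\cite{Simpson09} for background), there is a large gap between this method and its applications. A.~Freund, F.~Pakhomov and G.~Sold\`a~\cite{FPS} have shown that the minimal bad array lemma is equivalent to $\Pi^1_2$-comprehension over $\ATR$. On the other hand, the theorem of Nash-Williams on transfinite sequences is provable in $\ATR$, by work of A.~Marcone~\cite{Marcone96} and of Pakhomov and Sold\`a~\cite{PS}. Fra\"iss\'e's conjecture is provable in $\PCA$, as shown by A.~Montalb\'an~\cite{Montalban}, and even in weaker theories~\cite{FreundI,FKM}. Lower bounds are known already for the statement that particular finite orders are $\bqo$~\cite{Freund3,FMPS}, but that statement is provable in $\ATR$. Kruskal's theorem, which is the finite case of $\NW$, also lies well below $\PCA$~\cite{RW}. This leads to the following question:
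\begin{quote}
Does any of the classical applications of minimal bad arrays require axioms that go substantially beyond $\PCA$?
\end{quote}
We show that the very first application does. We know of no previous analysis of its strength.

Let $\KPR$ be Kripke-Platek set theory with infinity and full foundation, extended by the axioms
\begin{equation*}
\theta(\vec a)\to\exists z\,(\text{$z$ is transitive and non-empty}\land\vec a\in z\land\theta^z(\vec a))
\end{equation*}
for all formulas $\theta$. This theory contains $\mathsf{KPM}$ and thus $\Delta^1_2\text{-}\mathsf{CA}+\mathsf{BI}$, which is itself far stronger than $\PCA$ (see~\cite{RathjenRealm}).

\begin{theorem}\label{thm:unlabelled}
The theory $\KPR$ does not prove $\NW$. Each $\Pi^1_2$-theorem of $\KPR$ is provable in $\ACA+\NW$.
\end{theorem}

For comparison, the graph minor theorem is unprovable in $\PCA$ by a result of H.~Friedman, N.~Robertson and P.~Seymour~\cite{FRS}, while M.~Krombholz and M.~Rathjen~\cite{KR} have shown that it is provable in $\Pi^1_1\text{-}\mathsf{CA}+\mathsf{BI}$. Hence $\NW$ is strictly stronger than the graph minor theorem, over $\ACA$.

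In the labelled case we obtain an equivalence. Recall that $\ATR$ interprets a theory of hereditarily countable sets, in which the constructible hierarchy above $L_0(Z)=\omega\cup\{Z\}$ is available~\cite[Sections~VII.3 and~VII.4]{Simpson09}. We write $\prec_1$ for the relation of $\Sigma_1$-elementary substructure and consider the following stability principle.
\begin{equation*}
(\STAB)\quad\parbox[t]{.75\textwidth}{For each $Z\subseteq\N$ and each ordinal $\alpha\geq\omega$ there is an ordinal $\lambda>\alpha$ with $L_\lambda(Z)\prec_1L_{\lambda\cdot\alpha}(Z)$.}
\end{equation*}
The weaker relation with $\lambda+\alpha$ in place of $\lambda\cdot\alpha$ is the subject of Rathjen's ordinal analysis of stability~\cite{RathjenStab}.

\begin{theorem}\label{thm:labelled}
The statements $\NWL$ and $\STAB$ are equivalent over $\ATR$.
\end{theorem}

By Theorem~\ref{thm:unlabelled}, the base theory $\ATR$ does itself follow from $\NWL$ over $\ACA$. Both theorems remain valid when we only admit trees in which all degrees are at most six. We do not determine the precise strength of the unlabelled statement $\NW$, for which Theorem~\ref{thm:labelled} gives an upper bound. In the final section, we answer a question of Freund, Marcone, Pakhomov and Sold\`a~\cite{FMPS} by showing that the minimal bad array lemma is equivalent to $\Pi^1_2$-comprehension over $\RCA$.

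Let us describe the idea of the lower bounds. We try to build a well order of natural numbers by adding one new number after the other, for as long as some given operator proposes one. The stage at which such a process halts has strong reflection properties, as in the work of W.~Richter and P.~Aczel~\cite{RA} on non-monotone inductive definitions. We encode finite approximations to the process into trees, in such a way that an embedding between two of the trees forces the process to halt.

Several ingredients have precursors. A connection between labelled trees and arrays that change their value finitely often is central in~\cite{Montalban}, where it yields an upper bound. Our way of colouring slowly growing sequences goes back to C.~Di~Prisco and S.~Todor\v{c}evi\'c~\cite{DT}. Lemma~\ref{lem:pouzet} is due to M.~Pouzet~\cite{Pouzet}. Our proof of $\NWL$ follows the outline of Nash-Williams~\cite{NW} and D.~K\"uhn~\cite{Kuhn}. What is new there is the control over the ordinal ranks of the arrays.

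\section{From trees to paths}

In this section, we extract from $\NW$ and $\NWL$ a combinatorial principle that does not mention trees. The first step isolates the information that we need from an embedding.

\begin{definition}[$\ACA$]
A diagram consists of a quasi order $(D,\leq)$ on a subset of $\N$, sets $N(a)\subseteq\{b\mid b\leq a\}$ for $a\in D$, a colouring $c:D\to\{0,\ldots,k-1\}$, and a labelling $\ell:D\to Q$ into a quasi order. A relation $\simu$ on $D$ is a simulation if $a\simu b$ entails the following:
\begin{enumerate}[label=(S\arabic*)]
\item we have $a'\simu b$ for all $a'\leq a$,
\item there is a $b'\leq b$ with $a\simu b'$ and $c(a)=c(b')$ and $\ell(a)\leq_Q\ell(b')$ such that each $a''\in N(a)$ admits a $b''\in N(b')$ with $a''\simu b''$.
\end{enumerate}
\end{definition}

In a rooted tree, the branch at a vertex consists of this vertex and its descendants.

\begin{lemma}[$\ACA$]\label{lem:trees}
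For each diagram there are $Q$-labelled trees $T_a$ of maximal degree six, indexed by $a\in D$, such that any embedding of $T_a$ into $T_b$ yields a simulation with $a\simu b$.
\end{lemma}
\begin{proof}
We describe rooted trees $U_a$ for all $a\in D$ simultaneously. Formally, a vertex is a finite sequence that records the route from the root. The root of $U_a$ has label $\ell(a)$ and is called a main vertex of type $a$. It has four children. Two of them start finite paths with $c(a)+1$ and $2k-c(a)$ vertices. The other two start infinite paths, which we call the narrow ray and the wide ray. For $b\in N(a)$, the $b$-th vertex of the narrow ray has the root of a copy of $U_b$ as an additional child. For $b\leq a$, the same holds on the wide ray. To get $T_a$, we put a new root below $U_a$ and attach five leaves to it. All vertices that are not main receive some fixed label.

The root of $T_a$ has degree six, the main vertices have degree five, and all other degrees are at most three. So an embedding $h:T_a\to T_b$ maps the root to the root and main vertices to main vertices. It follows that $h$ maps the branches at distinct children of a vertex $u$ into the branches at distinct children of $h(u)$.

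Declare that $d\simu e$ holds if $h$ maps some main vertex $u$ of type $d$ into the branch at some main vertex of type $e$. We clearly have $a\simu b$. Condition (S1) holds because of the wide ray at $u$. For (S2), let $e'\leq e$ be the type of $h(u)$, so that we have $d\simu e'$ and $\ell(d)\leq_Q\ell(e')$. Among the branches at the four children of $u$, the two infinite ones must go into the two infinite ones at $h(u)$. Thus the finite paths go into the finite paths. These have $2k+1$ vertices in total on either side, which forces $c(d)=c(e')$. Furthermore, one of the infinite branches goes into the branch that contains the narrow ray at $h(u)$. Whichever it is, it contains a main vertex of any given type $d''\in N(d)$. The image of that vertex lies in a copy of $U_{e''}$ with $e''\in N(e')$, which yields $d''\simu e''$.
\end{proof}

In the next definition, one may think of $p\to q$ as a generalization of $p\not\leq q$, and of $\leq$ as a partial ranking.

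\begin{definition}[$\ACA$]
A system is a well-founded partial order $(P,\leq)$ with binary relations ${\Rightarrow}\subseteq{\to}$ on $P$ such that the following holds:
\begin{enumerate}[label=(P\arabic*)]
\item from $p\to q$ and $q'\leq q$ we get $p\to q'$,
\item for $p\to q$ there is a $p'\leq p$ with $p'\Rightarrow q$,
\item there are $p^0,p^1,\ldots$ with $p^i\to p^j$ for all $i<j$.
\end{enumerate}
A path is a non-empty sequence $a$, finite or infinite, with $a_0\Rightarrow a_1\Rightarrow\ldots$. A rule consists of a set $B$ of finite paths of length at least two, a partition of $B$ into a set $A$ of active paths and a set $H$ of halting paths, and an element $u^+<u_0$ of $P$ for each $u\in A$. Writing $u\tri v$ for $u^-\sqsubseteq v$, we require the following:
\begin{enumerate}[label=(R\arabic*)]
\item each infinite path has an initial segment in $B$, and no element of $B$ is a proper initial segment of another,
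\item for $u\in B$, no proper initial segment of $u^-$ lies in $B$,
\item for $u,v\in A$ with $u\tri v$ we have $u^+\to v^+$.
\end{enumerate}
\end{definition}

Thus a rule inspects a path and then either halts or lowers the first entry. The tree theorems guarantee that the former must happen.

\begin{proposition}[$\ACA$]\label{prop:paths}
Consider a system with a rule.
\begin{enumerate}[label=(\alph*)]
\item If $\NW$ holds, then any colouring $c$ of $H$ with finitely many colours is constant on some infinite sequence $u^0\tri u^1\tri\ldots$ in $H$.
\item If $\NWL$ holds, then any map $\ell:H\to Q$ into a non-empty $\bqo$ admits $u\tri v$ in $H$ with $\ell(u)\leq_Q\ell(v)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We treat both parts together, with a constant $\ell$ in (a) and a constant $c$ in (b). For $u,v\in H$, write $u\tri_cv$ if we have $u\tri v$ and $c(u)=c(v)$. The head of a path is its initial segment in $B$, if there is one.

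Let $D$ consist of all finite paths and of a new element $\overline u$ for each $u\in H$. For paths, we put $a'\leq a$ if we have $a\sqsubseteq a'$ or if $a'_i<a_i$ holds at the first position where the two have different entries. We put $\overline v\leq\overline u$ if a $\tri_c$-chain of length at least zero leads from $u$ to $v$. Each $\overline u$ lies below all paths. The remaining data is given by the following table, where all labels that are not specified are equal to a fixed element of $Q$.
\begin{center}
\begin{tabular}{l|l|l|l}
element & colour & set $N$ & label\\ \hline
path without head & length modulo $2$ & $\emptyset$ & \\
path with head $u\in A$ & $2$ & $\{\langle u^+\rangle\}$ & \\
path with head $u\in H$ & $4+c(u)$ & $\{\overline u\}$ & $\ell(u)$\\
$\overline u$ & $3$ & $\{\overline v\mid u\tri_cv\}$ &
\end{tabular}
\end{center}
Our assumption and Lemma~\ref{lem:trees} yield a simulation with $\langle p^i\rangle\simu\langle p^j\rangle$ for some $i<j$, where we refer to (P3). We first show that
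\begin{equation}\label{eq:halt}
\text{there are $u\tri_cv$ with $\ell(u)\leq_Q\ell(v)$ and $\overline u\simu\overline v$.}
\end{equation}

Call a pair $(a,b)$ of finite paths critical if we have $a\simu b$ and $a_0\to b_0$, and if $b\leq a^-$ holds unless $a$ has length one. The pair $(\langle p^i\rangle,\langle p^j\rangle)$ is critical. Given a critical pair $(a,b)$, take $b'\leq b$ as in (S2). In view of its colour, $b'$ is a path. We have $b'_0\leq b_0$, so that (P1) and (P2) provide a $p\leq a_0$ with $p\Rightarrow b'_0$. Then $a'=\langle p\rangle^\frown b'$ is a path with $a'\leq a$, and $(a',b')$ is critical by (S1). We distinguish three cases.
\begin{enumerate}[label=(\roman*)]
\item The path $a$ has no head. Then the lengths of $a$ and $b'$ have the same parity, which yields $a'\neq a$. We continue with $(a',b')$.
\item The path $a$ has a head $u\not\sqsubseteq a'$. Again we continue with $(a',b')$.
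\item The path $a$ has a head $u\sqsubseteq a'$. Since the colours agree, $b'$ has a head $v$ of the same kind. Both $u^-$ and $v$ are initial segments of $b'$, so that (R2) yields $u\tri v$. If $u$ and $v$ are halting, we get \eqref{eq:halt} from (S2). If they are active, then $(\langle u^+\rangle,\langle v^+\rangle)$ is critical by (S2) and (R3). We continue with this pair.
\end{enumerate}
If \eqref{eq:halt} fails, we thus obtain paths $a^0>a^1>\ldots$ such that $a^n$ and $a^{n+1}$ never have a common head. As $P$ is well-founded, an induction on $m$ shows that the $m$-th entry of $a^n$ is defined and constant for large $n$. The limit is an infinite path. Its head is the head of $a^n$ for all large $n$, which is a contradiction. This proves \eqref{eq:halt} and part~(b).

For (a), consider any $u,v$ with $\overline u\simu\overline v$ such that a $\tri_c$-chain of positive length leads from $u$ to $v$. Let $u\tri_cu'$ be its first step. By (S2) we find $\overline{v'}\leq\overline v$ and $v'\tri_cv''$ with $\overline{u'}\simu\overline{v''}$. A chain of positive length leads from $u'$ to $v''$. Starting with \eqref{eq:halt}, we can iterate this step to get an infinite sequence $u\tri_cu'\tri_c\ldots$ as required.
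\end{proof}

\section{Building towers}\label{sect:towers}

We now describe transfinite recursions that create their own index set, and we show how they give rise to systems and rules.

A tower is a linear order $K$ on a subset of $\N$ together with functions $f_e:\N\to\N$ for $e\in K$. We write $K_{<e}$ for the tower that consists of the elements below $e$ in $K$. The restriction $K\res x$ consists of the order on $K\cap\{0,\ldots,x-1\}$ and the finite sequences $f_e\res x$ for its elements. Such a finite object is called an $x$-tower. By $\omega\cdot K$ we mean the lexicographic order on $K\times\N$.

\begin{definition}[$\ACA$]
An operator is a set $R$ of pairs $(k,\tau)$, where $k$ is an $x$-tower and $\tau\in\N^x$ for some $x$, that is closed under simultaneous restriction. A solution for a tower $K$ is a function $f$ with $(K\res x,f\res x)\in R$ for all $x$. We call $K$ an $R$-tower if each $f_e$ is a solution for $K_{<e}$ with $f_e(0)=e+1$. It is maximal if no solution for $K$ has $f(0)=e+1$ with $e\notin K$.
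\end{definition}

Any $\Pi^0_1$-condition on $K$ and $f$, possibly with set parameters, can be written as an operator. We will need that solutions are unique in a rather specific sense.

\begin{definition}[$\ACA$]
Consider numbers $0<x_0<x_1<\ldots$. A function $f$ is bounded if $f(i)\leq x_{n+1}$ holds for all $n$ and all $i<x_n$. It is eventually bounded if this holds for all large $n$. An infinite descending sequence of elements $(d_j,m_j)\in\omega\cdot K$ is slow if there is an $n$ with $d_j,m_j<x_{n+j}$ for all $j$. An operator is determinate if the following holds for any tower $K$ and any choice of the $x_n$: when $K$ has two different bounded solutions, $\omega\cdot K$ contains a slow descending sequence.
\end{definition}

If a descending sequence $j\mapsto d_j$ in $K$ is eventually bounded, then $j\mapsto(d_j,0)$ is slow, as we have $j<x_{n+j}$ for all $n$.

For the rest of this section, we fix a determinate operator $R$ and a number $M$. Let $P$ consist of all triples $p=(x^p,k^p,t^p)$ in which $x^p$ is a positive number, $k^p$ is an $x^p$-tower with $(k^p_{<e},f_e)\in R$ and $f_e(0)=e+1$ for all its elements $e$, and $t^p$ is a function from $k^p\times\{0,\ldots,x^p-1\}$ to $\N$. The purpose of $t^p$ is to exclude slow descending sequences. We define three relations, where initial segments of towers are understood to carry the same functions $f_e$.
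\begin{itemize}
\item We have $q\leq p$ if $x^q=x^p$ holds, $k^p$ is an initial segment of $k^q$, and $t^q$ extends~$t^p$.
\item We have $p\to q$ if $x^p<x^q$ holds, $k^p$ is an initial segment of $k^q\res x^p$, and we have $t^p(e,m)>t^q(d,l)$ whenever both sides are defined and $(d,l)$ is smaller than $(e,m)$ in $\omega\cdot k^q$.
\item We have $p\Rightarrow q$ if $p\to q$ and $k^p=k^q\res x^p$ hold.
\end{itemize}
This yields a system. Indeed, $\leq$ is well-founded since an $x$-tower has at most $x$ elements. Condition (P1) holds because an end extension of $k^q$ adds nothing below the elements of $k^p$. For (P2) we extend $k^p$ to $k^q\res x^p$ and choose the new values of $t$ above all values of $t^q$. For (P3) we take the triples with empty towers.

\begin{lemma}[$\ACA$]\label{lem:limit}
An infinite path $p_0,p_1,\ldots$ determines numbers $x_n=x^{p_n}$ and an $R$-tower $K$ with $K\res x_n=k^{p_n}$ for all $n$. There is no slow descending sequence in $\omega\cdot K$.
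\end{lemma}
\begin{proof}
The first claim is immediate. A slow sequence would yield a descending sequence of natural numbers $t^{p_{n+j}}(d_j,m_j)$.
\end{proof}

Consider a finite path $a=\langle p_0,\ldots,p_m\rangle$ with $m\geq1$ and write $x_n=x^{p_n}$. A candidate for $a$ is a sequence $\tau$ of length $x_{m-1}$ with $(k^{p_{m-1}},\tau)\in R$ and $\tau(i)\leq x_{n+1}$ for all $n<m$ and $i<x_n$. We say that $a$ is settled if we have $m\geq\max(x_0,M)$ and any two candidates agree below $x_0$.

Let $B$ consist of the $\sqsubseteq$-minimal paths $u$ such that $u^-$ is settled. A candidate for $u$ is also one for $u^-$, so that $u$ is settled whenever $u^-$ is. We declare that $u\in B$ is active if it has a candidate $\tau$ with $\tau(0)=e+1$ for some $e<x_0$ outside of $k^{u_0}$. In this case, $u^+$ results from $u_0$ when we add $e$ as a new largest element, with $f_e=\tau\res x_0$ and
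\begin{equation*}
t^{u^+}(e,m)=m+1+\max\bigl(\{0\}\cup\operatorname{rng}t^{u_0}\cup\ldots\cup\operatorname{rng}t^{u_{m+1}}\bigr)\quad\text{for }m<x_0.
\end{equation*}

\begin{lemma}[$\ACA$]
The given data constitutes a rule.
\end{lemma}
\begin{proof}
Each finite path has finitely many candidates, and these restrict to candidates for its initial segments. If an infinite path had no settled initial segment, K\"onig's lemma would thus yield two bounded solutions for its tower that differ below $x_0$. Since $R$ is determinate, this contradicts Lemma~\ref{lem:limit}. By applying this observation to the shift of a given path, we get (R1).

If $v\in B$ is a proper initial segment of $u^-$, then $\langle u_0\rangle^\frown v$ is a proper initial segment of $u$ with a settled shift. So $u$ does not lie in $B$, which shows (R2).

For (R3), consider active paths $u\tri v$ with candidates $\tau$ and $\tau'$. Both $\tau$ and a restriction of $\tau'$ are candidates for the settled path $u^-$. Hence they agree below $x^{u_1}$. So $u^+$ and $v^+$ add the same element $e$, and $k^{u^+}$ is a restriction of $k^{v^+}$. The inequalities for the old values of $t^{u^+}$ hold since we have $u_0\to u_1=v_0$. The new value $t^{u^+}(e,m)$ exceeds all values of $t^{v_0}$. It also exceeds $t^{v^+}(e,l)$ for $l<m$, because $v_0,\ldots,v_{l+1}$ are among $u_0,\ldots,u_{m+1}$.
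\end{proof}

\begin{lemma}[$\ACA$]\label{lem:halting}
Given halting paths $u^0\tri u^1\tri\ldots$, their first entries form an infinite path. Its tower $K$ has no eventually bounded solution $f$ with $f(0)=e+1$ and $e\notin K$.
\end{lemma}
\begin{proof}
Each $u^n$ is an initial segment of the sequence $u^n_0,u^{n+1}_0,\ldots$, which yields the first claim. If $f$ was as indicated, then a restriction of $f$ would be a candidate for $u^n$ when $n$ is large. As we eventually have $e<x_n$, this would make $u^n$ active.
\end{proof}

It remains to ensure that the relevant functions are eventually bounded. In both of the following sections, we achieve this with the same device. For $f:\N\to\N$, put $\hat f(y)=\max\{y+1,f(0),\ldots,f(y)\}$, and let $\pi_f(y)$ be the least $l$ with $\hat f^l(0)>y$. The function $\pi_f$ is non-decreasing and unbounded, and $\pi_f(y)$ depends on $f\res(y+1)$ only. Since $\hat f$ is non-decreasing, we have
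\begin{equation}\label{eq:pi}
\pi_f(z)\geq\pi_f(y)+2\quad\Longrightarrow\quad z\geq\hat f(y).
\end{equation}

\section{Unlabelled trees and reflection}

In this section we prove Theorem~\ref{thm:unlabelled}. The number $n$ in the next two results is fixed externally, so that $n$-th Turing jumps exist in $\ACA$.

\begin{lemma}[$\ACA$]\label{lem:colouring}
There is a function $c$ with finitely many values such that the following holds for all $g:\N\to\N$ and $0<x_0<x_1<\ldots$. If
\begin{equation*}
c(x_i,\ldots,x_{i+n+3},g\res x_{i+n+3})
\end{equation*}
does not depend on $i$, then every function that is computable from the $n$-th jump of $g$ is eventually bounded.
\end{lemma}
\begin{proof}
We represent the jump of $g$ by a function $g'$. Let $g'(\langle e,j\rangle)$ be the least $s>0$ such that program $e$ with oracle $g\res s$ and input $j$ halts within $s$ steps with an output below $s$. If there is no such $s$, the value is $0$. We define $(g\res y)'$ in the same way but require $s\leq y$.

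We first describe a colouring of the tuples $(x_i,\ldots,x_{i+3},g\res x_{i+3})$ that can only be constant when $g'$ is bounded. Let $d_i$ be the least $d<x_i$ with $x_{i+1}<g'(d)\leq x_{i+2}$, if it exists. The tuple determines $d_i$ and $d_{i+1}$. Its colour is $0$ if $d_i$ is undefined. It is $2$ or $3$ if we have $d_i<d_{i+1}$, according to the parity of $\pi_f(d_i)$ for $f=(g\res x_{i+3})'$. Otherwise the colour is $1$.

If the colour is always $0$, then $g'$ is bounded. For any other constant colour, all $d_i$ are defined, and they are clearly distinct. This excludes colour $1$. Now assume that the $d_i$ are increasing. For $d\leq d_i$ we get $g'(d)\leq x_{i+2}$, as we would otherwise have $d_j\leq d$ for some $j>i$. So the colour records the parity of $\pi_{g'}(d_i)$. In view of $d_{i+1}<x_{i+1}<g'(d_i)$, implication~\eqref{eq:pi} yields $\pi_{g'}(d_{i+1})\leq\pi_{g'}(d_i)+1$. Since these values are non-decreasing and unbounded, their parity is not constant.

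Now put $g_0=g$ and $g_{j+1}=g_j'$. If $g_{j+1}$ is bounded, we have
\begin{equation*}
g_{j+1}\res x_i=(g_j\res x_{i+1})'\res x_i.
\end{equation*}
By iterating this formula, we compute from $x_i,\ldots,x_{i+n+3}$ and $g\res x_{i+n+3}$ a guess for $g_j\res x_{i+3}$, for each $j\leq n$. The guess is correct when $g_1,\ldots,g_j$ are bounded. Let $c$ list the colours of these $n+1$ guesses. If $c$ is constant, it follows inductively that $g_1,\ldots,g_{n+1}$ are bounded.

Finally, let $h$ be computable from $g_n$. We may assume that it is non-decreasing. Take a program $e$ for $j\mapsto h((j+1)^3)$. As Cantor pairing is quadratic, each large $y$ admits a $j$ with $\langle e,j\rangle<y\leq(j+1)^3$. For $y=x_i$ we get $h(x_i)<g_{n+1}(\langle e,j\rangle)\leq x_{i+1}$.
\end{proof}

\begin{proposition}[$\ACA+\NW$]\label{prop:pseudo}
Consider a set $Z$ and an operator $R$ such that each tower $K$ has a unique solution, which is computable from $(K\oplus Z)^{(n)}$. Then there is a maximal $R$-tower $K$ in which each non-empty subset that is computable from $(K\oplus Z)^{(n)}$ has a least element.
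\end{proposition}
\begin{proof}
The operator is trivially determinate. We use the rule from Section~\ref{sect:towers} with $M=n+3$. Code $K\oplus Z$ by a function $g$ such that $g\res x$ is determined by $K\res x$ and $Z$. A halting path then determines $x_0,\ldots,x_{n+3}$ and $g\res x_{n+3}$, so that Lemma~\ref{lem:colouring} assigns a colour to it. Proposition~\ref{prop:paths}(a) yields a sequence $u^0\tri u^1\tri\ldots$ of constant colour. For the associated tower $K$, every function that is computable from $(K\oplus Z)^{(n)}$ is eventually bounded. Thus $K$ is maximal by Lemma~\ref{lem:halting}. By Lemma~\ref{lem:limit}, no such function is a descending sequence in $K$. A non-empty subset without least element would compute one.
\end{proof}

Any arithmetical definition of the values $f(0)$ and $f(2d+1)$ in terms of $K$ and $Z$ can be completed to an operator as in the proposition, for sufficiently large $n$. One lets the remaining values of $f$ list minimal Skolem functions, which turns the definition into a $\Pi^0_1$-condition with a unique solution (see~\cite[Lemma~V.5.4]{Simpson09}).

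\begin{proof}[Proof of Theorem~\ref{thm:unlabelled}]
Fix a finite part $\mathsf T$ of $\KPR$. We may assume that it proves $\ACA$, which is finitely axiomatizable. Since $\Delta_0$-collection follows from reflection, we may also assume that it does not occur among the axioms of $\mathsf T$. Arguing in $\ACA+\NW$, we show that any set $Z$ lies in a model of $\mathsf T$ with standard natural numbers.

We view each tower $K$ as a structure for set theory, in which $d$ is an element of $e$ if we have $d<_Ke$ and $f_e(2d+1)=1$. Note that $K$ is an end extension of each $K_{<e}$. A subset of $K$ is represented if it consists of the elements of some $e\in K$. We call $d_m$ a numeral for $m$ if there are $d_0,\ldots,d_m$ such that the elements of each $d_i$ are precisely $d_0,\ldots,d_{i-1}$. A request is a number that codes one of the following tasks, with parameters in $K$.
\begin{enumerate}[label=(\roman*)]
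\item Form the empty set, a pair, a union, or the set that is required by an instance of $\Delta_0$-separation from $\mathsf T$.
\item Form the set of all numerals, or the set of numerals for elements of $Z$. This request is only available if every number has a numeral.
\item Form the set of all elements of $K$, in order to reflect $\theta(\vec a)$. Here the reflection axiom for $\theta$ belongs to $\mathsf T$. This request is only available if $K$ is non-empty and satisfies $\theta(\vec a)$.
\end{enumerate}
Given $K$, look for the least available request $e\notin K$ whose set is not represented. If it exists, put $f(0)=e+1$ and let $d\mapsto f(2d+1)$ be the characteristic function of that set. Otherwise, let these values be $0$. As only finitely many formulas are involved, this is an arithmetical definition. Let $K$ be a maximal tower as in Proposition~\ref{prop:pseudo}, for large $n$.

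The structure $K$ is extensional, because no set is added when it is already represented. Now consider an available request $e$. By maximality, its set is represented or we have $e\in K$. In the second case, $e$ represents the set that it requested in $K_{<e}$. For requests of types (i) and (ii), this is the same set as in $K$. So $K$ satisfies pairing, union and the relevant instances of separation. By induction, every number has a numeral. Thus the numerals form a set, which is the $\omega$ of $K$, and $Z$ is represented. The set for a request of type (iii) is never represented, since nothing is an element of itself. Hence we have $e\in K$, and $e$ is a non-empty transitive set that contains $\vec a$ and satisfies $\theta(\vec a)$. Finally, the instances of foundation in $\mathsf T$ hold when $n$ is large enough, because the $<_K$-least element of a definable class is minimal with respect to membership.

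If $\mathsf T$ proves a $\Pi^1_2$-sentence $\forall X\exists Y\psi(X,Y)$, our model provides a $Y$ with $\psi(Z,Y)$. This yields the second claim of the theorem. We also learn that $\ACA+\NW$ proves the consistency of $\mathsf T$ (see~\cite[Theorem~II.8.10]{Simpson09}). If $\KPR$ did prove $\NW$, a suitable $\mathsf T$ would thus prove its own consistency, against G\"odel's theorem.
\end{proof}

\section{From labelled trees to stability}

With labels we can obtain towers that are really well ordered. In view of Theorem~\ref{thm:unlabelled}, we may now use all $\Pi^1_2$-theorems of $\PCA$. These include $\ATR$ and thus the clopen Ramsey theorem, which says that any array with finitely many values is constant on $[W]^\omega$ for some infinite $W$.

Given an irreflexive relation $\tri$ on $H\subseteq\N$, Pouzet~\cite{Pouzet} defines a partial order $Q$ on $H$ by recursion on $m$. One has $m<_Qm'$ if $m<m'$ holds, $m\tri m'$ fails, and $l<_Qm$ implies $l<_Qm'$ for all $l$. In particular, $m\tri m'$ entails $m\not\leq_Qm'$. We include a proof of his result in order to confirm the base theory. Note that the statement is $\Pi^1_2$, since a subbarrier is determined by an infinite subset of the base.

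\begin{lemma}[$\PCA$; \cite{Pouzet}]\label{lem:pouzet}
For any bad $Q$-array on a barrier, there is an array $G$ on a subbarrier with $G(X)\tri G(X^-)$ for all $X$.
\end{lemma}
\begin{proof}
Marcone~\cite{Marcone96} has proved the locally minimal bad array lemma in $\PCA$. It yields a bad $G$ on a subbarrier $B$ such that no bad array on a subbarrier of $B$ is pointwise $<_Q$-smaller. By the clopen Ramsey theorem, we may assume that $G(X)<G(X^-)$ holds in $\N$ for all $X$, and that the truth value of $G(X)\tri G(X^-)$ is constant. Suppose that it is false. Then each $X$ has a least $l(X)<_QG(X)$ with $l(X)\not\leq_QG(X^-)$. This yields a bad array $l$, as we have $l(X^-)<_QG(X^-)$.

To get a contradiction, it suffices to make $l(X)$ depend only on the initial segment $s\in B$ of $X$. Split off consecutive pieces $s,u,u'$ from $X$, where $u$ and $u'$ are the shortest non-empty pieces such that $s\cup u$ and $s\cup u'$ determine values of $l$. Pass to a set on which these two values are always equal or always different. The latter is impossible, since only finitely many values occur for fixed $s$. In the former case, the value does not depend on $u$, as any two pieces can be compared with a third.
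\end{proof}

\begin{proposition}[$\ACA+\NWL$]\label{prop:well-ordered}
For each determinate operator $R$ there is a maximal $R$-tower that is well ordered.
\end{proposition}
\begin{proof}
Consider the rule from Section~\ref{sect:towers} with $M=1$. Let $Q$ be Pouzet's order for the relation $\tri$ on the halting paths. By Proposition~\ref{prop:paths}, the set $H$ is non-empty and $Q$ is no $\bqo$. So we get an array $G:[V]^\omega\to H$ with $G(X)\tri G(X^-)$ for all $X$. Each $X$ yields a sequence $G(X)\tri G(X^-)\tri\ldots$ and hence an $R$-tower $K^X$. The associated numbers are $x_n=\mu(X^{-n})$, where $\mu(X)$ is the number $x^p$ for the first entry $p$ of $G(X)$.

We have $K^X=K^{X^-}$, so that $K^X=K^V$ holds when $X$ and $V$ have a common tail. For arbitrary $X$, the restriction $K^X\res x_n$ is determined by a finite initial segment of $X$, which we can continue by a tail of $V$. Hence all $K^X$ are equal to a single tower $K$.

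In view of Lemmas~\ref{lem:limit} and~\ref{lem:halting}, it is now enough to show that any given function $f$ is bounded for some choice of $X$. Pass to an infinite subset of $V$ on which the parity of $\pi_f(\mu(X))$ and the truth value of $\pi_f(\mu(X))<\pi_f(\mu(X^-))$ are constant. The inequality must hold, because the $x_n$ are unbounded. We thus get $\pi_f(x_{n+1})\geq\pi_f(x_n)+2$ and can conclude by~\eqref{eq:pi}.
\end{proof}

To derive stability, we use the ramified language of set theory (see~\cite{Buchholz}, and~\cite{CR} for a version above a given set). Let us state the facts that we need. For a linear order $J$ with a least element, the language has constants for the elements of $\omega\cup\{Z\}$. For each $j\in J$, it has terms $\mathsf L_j$ and $\{x\in\mathsf L_j\mid\theta^{\mathsf L_j}(x,\vec a)\}$ of level $j$, where the $\vec a$ are constants or terms of lower level. In a sentence, all quantifiers are bounded by terms. Each sentence is associated with a possibly infinite disjunction or conjunction of other sentences, its components. It also has a rank in $\omega\cdot(\omega+1+J)$ that exceeds the ranks of its components, where the summand $\omega+1$ accounts for the constants. This syntax is uniformly computable from $J$ and $Z$. If $J$ is well ordered, then $\mathsf L_j$ denotes $L_j(Z)$, the constants and the terms of level below $j$ denote precisely the elements of that set, and a sentence is true precisely if its disjunction or conjunction is.

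\begin{proposition}[$\ACA$]\label{prop:lower}
From $\NWL$ we can derive $\STAB$.
\end{proposition}
\begin{proof}
Fix $Z$ and $\alpha\geq\omega$, and write $L_\gamma$ for $L_\gamma(Z)$. Given a tower $K$, consider the ramified language over $J=(\alpha+K)\cdot(\alpha+1)$. Let $\kappa$ and $\kappa\alpha$ be the least elements of the copies of $\alpha+K$ with index $1$ and $\alpha$. We code sentences by positive numbers, in such a way that a code bounds the natural numbers and the elements of $K$ that occur in the rank. A request is a number $e$ that codes a formula $\theta$ and a tuple $\vec a$ of constants and terms of level below $\kappa$. Let $A_e$ be the sentence $\theta(\mathsf L_\kappa,\vec a)$ relativized to~$\mathsf L_{\kappa\alpha}$.

A function $f$ assigns truth values as follows: a disjunctive sentence $i$ is true if we have $f(i)>0$, and a conjunctive one is true if we have $f(i)=0$. A witness for $i$ is a true component in the first case and a false component in the second. We declare that $f$ is a solution for $K$ if the following $\Pi^0_1$-conditions hold.
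\begin{enumerate}[label=(\roman*)]
\item If $i>0$ is a sentence with a witness, then $f(i)-1$ is its least witness. For all other $i>0$ we have $f(i)=0$.
\item If there is a request $e\notin K$ such that $A_e$ is true, then $f(0)-1$ is the least one. Otherwise we have $f(0)=0$.
\end{enumerate}

Let us show that this operator is determinate. Two different solutions $f$ and $g$ must disagree on the truth value of some sentence $i_0$. If they disagree on $i_j$, then precisely one of $f(i_j)$ and $g(i_j)$ is positive. It names a witness $i_{j+1}<\max(f(i_j),g(i_j))$, on which the solutions disagree again. If both are bounded, $i_0<x_n$ thus entails $i_j<x_{n+j}$ for all $j$. The ranks of the $i_j$ descend. As $\alpha$ is well-founded, they eventually stay within a single copy of $\omega\cdot K$, where they form a slow descending sequence.

Let $K$ be a maximal well-ordered tower, and let $\lambda$ be the order type of $\alpha+K$. Arithmetical transfinite recursion yields a solution for $K$. By transfinite induction, this solution and all $f_e$ assign the correct truth values. So maximality means that each request $e$ with true $A_e$ lies in $K$. But then $A_e$ was already true for $K_{<e}$, where its terms $\vec a$ had the same denotation. For $\vec a\in L_\lambda$ we obtain
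\begin{equation}\label{eq:reflect}
L_{\lambda\cdot\alpha}\vDash\theta(L_\lambda,\vec a)\quad\Longrightarrow\quad\vec a\in L_\xi\text{ and }L_{\xi\cdot\alpha}\vDash\theta(L_\xi,\vec a)\text{ for some $\xi\in[\alpha,\lambda)$}.
\end{equation}
In particular, each first-order statement that holds in $L_\lambda$ does already hold in a smaller level. Hence $\lambda>\alpha$ is a limit and $L_\lambda$ is admissible. It follows that $\xi<\lambda$ entails $\xi\cdot\alpha<\lambda$. For $\Sigma_1$-formulas, \eqref{eq:reflect} now yields $L_\lambda\prec_1L_{\lambda\cdot\alpha}$.
\end{proof}

\section{From stability to labelled trees}

In this section we complete the proof of Theorem~\ref{thm:labelled}. We continue to write $L_\gamma$ for $L_\gamma(Z)$ and use the following standard facts (see~\cite{Barwise} and~\cite[Section~VII.4]{Simpson09}).
\begin{itemize}
\item The sequence of levels and the canonical well order $<_L$ are uniformly $\Sigma_1$-definable in limit levels.
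\item An admissible level supports $\Sigma_1$-recursion, is closed under ordinal arithmetic, and contains the rank function of each well-founded tree of finite sequences that belongs to it.
\item If $\gamma$ is a limit and $L_\gamma$ contains such a tree of rank $\delta$, then the rank function lies in $L_{\gamma+\omega\cdot(\delta+1)}$. So does the result of any arithmetical recursion on the rank with parameters in $L_\gamma$.
\end{itemize}
If we have $L_\lambda\prec_1L_{\lambda\cdot\alpha}$, then any first-order statement about $L_\lambda$ reflects to a transitive element of $L_\lambda$, so that the latter is admissible. The hyperjump of $Z$ is then definable over $L_\lambda$. Thus $\ATR+\STAB$ contains $\PCA$.

The rank of a block, or of an array on it, is the rank of the tree of initial segments of its elements. We first record a bound from the usual proof of the clopen Ramsey theorem.

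\begin{lemma}[$\ATR$]\label{lem:ramsey}
If $\gamma$ is a limit and $c\in L_\gamma$ is a finite colouring of a block of rank $\delta$, then there is an infinite homogeneous set in $L_{\gamma+\omega\cdot(\delta+2)}$.
\end{lemma}
\begin{proof}
By recursion on $\eta\leq\delta$, we extend $c$ to the nodes of rank $\eta$ and define infinite sets $W_\eta$ that decrease modulo finite sets. Let $W_0$ be the base. For $\eta>0$, form a pseudo-intersection of the previous sets, which are enumerated by the nodes of smaller rank. By diagonalization, thin it out to a set $W_\eta$ such that, for each node $s$ of rank $\eta$, the colour $c(s\cup\{m\})$ has the same value for almost all $m\in W_\eta$. Call this value $c(s)$. Each step is arithmetical. Finally, choose $w_0<w_1<\ldots$ in $W_\delta$ with $c(s\cup\{w_i\})=c(s)$ for all inner nodes $s\subseteq\{w_0,\ldots,w_{i-1}\}$.
\end{proof}

Consider a constructible bad array $F$ of rank $\delta$, and let $\gamma$ be the least limit with $F\in L_\gamma$. By an improvement of $F$ we mean a bad array $G<'F$. We call it quick if $G$ and its rank function lie in $L_{\gamma+\omega\cdot(\delta+\omega)\cdot\omega}$. This leaves room for any finite number of arithmetical constructions and of applications of Lemma~\ref{lem:ramsey} to blocks of rank below $\delta+\omega$.

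The next result is our substitute for the minimal bad array lemma. Its proof combines the splicing of arrays from~\cite{Laver78} (see also~\cite{FPS}) with a transfinite iteration as in~\cite{Simpson85}. The estimate~\eqref{eq:rank} explains why the product $\lambda\cdot\alpha$ appears in $\STAB$.

\begin{proposition}[$\ATR+\STAB$]\label{prop:minimal}
Assume that $Z$ computes a quasi order $P$, a partial ranking $\leq'$ of $P$, and a bad $P$-array $F_0$. Then there is a constructible bad array without quick improvement.
\end{proposition}
\begin{proof}
Assume the contrary. Write $|p|$ for the height of $p$ with respect to $<'$, and let $\rho$ be an ordinal above all these heights. For $\alpha=(\rho+1)\cdot\omega$, take $\lambda>\alpha$ with $L_\lambda\prec_1L_{\lambda\cdot\alpha}$. We construct bad arrays $F_\xi$ on blocks $B_\xi$ with decreasing bases $V_\xi$. Writing $s_\xi(X)$ for the initial segment of $X$ in $B_\xi$, we maintain the following for $\eta<\xi$ and $X\in[V_\xi]^\omega$:
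\begin{equation}\label{eq:invariant}
\parbox{.8\textwidth}{either $s_\xi(X)=s_\eta(X)$ and $F_\xi(X)=F_\eta(X)$ hold, or $s_\xi(X)$ properly extends $s_\eta(X)$ and we have $F_\xi(X)<'F_\eta(X)$.}
\end{equation}

In the successor step, take the $<_L$-least pair of an improvement $G$ of $F_\xi$ and a rank function for it. Let $W$ be the base of $G$. Refine its block to a block $C$ in which each element properly extends one of $B_\xi$. We say that the $s\in B_\xi$ with $s\subseteq W$ are retired at stage $\xi$. Let $k_\xi$ be the least value of $\max s$ for such an $s$, and put
\begin{equation*}
V_{\xi+1}=W\cup\{m\in V_\xi\mid m\leq k_\xi\},\qquad B_{\xi+1}=C\cup\{s\in B_\xi\mid s\subseteq V_{\xi+1}\text{ and }s\not\subseteq W\}.
\end{equation*}
For $X\in[V_{\xi+1}]^\omega$, the choice of $k_\xi$ ensures that $s_\xi(X)\subseteq W$ is equivalent to $X\subseteq W$. Hence $B_{\xi+1}$ is a block. Put $F_{\xi+1}(X)=G(X)$ for $X\subseteq W$ and $F_{\xi+1}(X)=F_\xi(X)$ otherwise. This array is bad, since $X\subseteq W$ entails $X^-\subseteq W$ and since we always have $F_{\xi+1}(X^-)\leq'F_\xi(X^-)$.

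At a limit $\xi$, let $V_\xi$ be the intersection of the previous bases. To see that it is infinite, note that no $s$ is retired twice, due to~\eqref{eq:invariant}. So for any $m$ there is an $\eta_0<\xi$ such that $k_\eta>m$ holds for all $\eta\in[\eta_0,\xi)$. The least of these numbers $k_\eta$ is never removed from the base. Let $B_\xi$ consist of the $s\subseteq V_\xi$ that lie in $B_\eta$ for all large $\eta<\xi$, and keep their values. For each $X\in[V_\xi]^\omega$, both $s_\eta(X)$ and $F_\eta(X)$ are eventually constant, because $<'$ is well-founded. Thus $B_\xi$ is a block and $F_\xi$ is bad.

A quick improvement of an array in $L_\lambda$ lies in $L_\lambda$ as well. By $\Sigma_1$-recursion we get $F_\xi\in L_\lambda$ for all $\xi<\lambda$, and each of these arrays has rank below $\lambda$. Their sequence and the array $F_\lambda$ are definable over $L_\lambda$.

Suppose that $s\subseteq V_\lambda$ lies in $B_\xi$ for some $\xi<\lambda$, with value $p$. We claim that
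\begin{equation}\label{eq:rank}
\text{$s$ has rank below $\lambda\cdot(|p|+1)$ in the tree of $B_\lambda$.}
\end{equation}
This is shown by induction on $|p|$. If $s$ is not retired before $\lambda$, its rank is zero. If it is retired at stage $\eta<\lambda$, then its extensions in $B_{\eta+1}$ have values $p'<'p$. Those that are contained in $V_\lambda$ have rank below $\lambda\cdot|p|$, by the induction hypothesis. So the rank of $s$ is at most $\lambda\cdot|p|+\delta$, where $\delta<\lambda$ is the rank of $B_{\eta+1}$. This proves~\eqref{eq:rank}. The same argument with $B_0$ shows that $F_\lambda$ has rank below $\lambda\cdot(\rho+1)$.

In view of $\omega\cdot\lambda=\lambda$, a quick improvement of $F_\lambda$ thus lies in $L_{\lambda\cdot\alpha}$. So the step from $\lambda$ to $\lambda+1$ can be carried out in this level. It retires some $s\in B_\lambda$. Now $L_{\lambda\cdot\alpha}$ satisfies the $\Sigma_1$-statement that some level contains an initial part of our construction in which $s$ is retired. Here we use that the construction is absolute, since the blocks of the improvements are certified by rank functions. The same statement holds in $L_\lambda$. Hence $s$ was retired before stage $\lambda$, which contradicts $s\in B_\lambda$.
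\end{proof}

The classical proofs of $\NW$ invoke a form of Higman's lemma to deal with the children of a vertex. To get a quick improvement, we use a counting argument instead. For subsets $C$ and $C'$ of a quasi order, write $C\leq_1C'$ if there is an injection $\iota:C\to C'$ with $p\leq\iota(p)$ for all $p\in C$.

\begin{lemma}[$\ATR$]\label{lem:hall}
Let $X\mapsto C(X)$ be an array of subsets of a quasi order $P$, such that each $C(X)$ is $\wqo$ and we have $C(X)\not\leq_1C(X^-)$. Then there is a bad array $G$ on an infinite subset of the base with $G(X)\in C(X)$ for all $X$.
\end{lemma}
\begin{proof}
Say that $S$ covers $q$ if we have $p\leq q$ for some $p\in S$. We first show that there is a finite $S(X)\subseteq C(X)$ that covers fewer than $|S(X)|$ elements of $C(X^-)$. Call $p$ rare if only finitely many elements of $C(X^-)$ lie above it. Since $C(X^-)$ is $\wqo$, it has only finitely many rare elements, and anything above a rare element is rare. If no $S(X)$ did exist, then $C(X)$ would have only finitely many rare elements, and Hall's marriage theorem would provide a suitable injection on them. We could extend it to the other elements one by one, against the assumption. We choose $S(X)$ with the least possible code.

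Let $\nu(X)$ be the least $j$ with $|S(X)|\leq j!$. Shrink the base so that the parity of $\nu(X)$ and the truth value of $\nu(X)<\nu(X^-)$ are constant.

First assume that the inequality fails. If a finite set $s$ determines a value of $\nu$, this value bounds $\nu(Y)$ for all $Y$ above $s$, as $Y$ results from $s\cup Y$ by shifts. So we can shrink the base until $|S(X)|$ is constant. Then $S(X)$ fails to cover some element of $S(X^-)$. After shrinking once more, it is always the $j$-th element for a fixed $j$. Let $G(X)$ be the $j$-th element of $S(X)$.

In the remaining case, we always have $\nu(X^-)\geq\nu(X)+2$. Suppose that the base has $i\geq1$ elements $m$ below $\min Y$. We then get $\nu(Y)\geq2i$. Together, the sets $S(\{m\}\cup Y)$ cover at most
\begin{equation*}
i\cdot(\nu(Y)-2)!\leq(\nu(Y)-1)!<|S(Y)|
\end{equation*}
elements of $S(Y)$. Let $G(Y)$ be the first element of $S(Y)$ that none of them covers, which also makes sense for $i=0$. In both cases, $G(X)$ lies in $S(X)$ while $S(X)$ does not cover $G(X^-)$. Hence $G$ is bad.
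\end{proof}

Together with Proposition~\ref{prop:lower}, the following establishes Theorem~\ref{thm:labelled}.

\begin{proposition}[$\ATR+\STAB$]
If $Q$ is $\bqo$, then any countable family of $Q$-labelled trees is $\bqo$ under embeddability.
\end{proposition}
\begin{proof}
We make the trees disjoint and choose roots. For vertices $v$ and $w$, write $v\preceq w$ if there is an injection from the branch at $v$ into the branch at $w$ that preserves infima and does not decrease labels. Such a map is an embedding, so it suffices to show that $\preceq$ is $\bqo$. This relation and the sets below exist by $\Pi^1_1$-comprehension, and witnesses can be selected by $\Sigma^1_1$-choice.

We begin with a criterion for $v\preceq w$ that depends on a set $I$ of vertices. Let $n(x)\leq\omega$ be the number of children of $x$ that lie in $I$, and let $C(x)$ be the set of its other children. Write $x\ll y$ if the label of $x$ is at most that of $y$ and we have $n(x)\leq n(y)$ as well as $C(x)\leq_1C(y)$. Let $E(v)$ consist of $v$ and the vertices that are reached from $v$ by repeatedly passing to a child in $I$. We claim the following:
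\begin{equation}\label{eq:criterion}
\parbox{.8\textwidth}{if all $x\in E(v)$ and $z\in E(w)$ admit a $y\in E(w)$ with $x\ll y$ and $y\preceq z$, then we have $v\preceq w$.}
\end{equation}
To see this, we recursively assign to each $x\in E(v)$ a vertex $z_x\in E(w)$ and a map $g_x$ that witnesses $z_x\preceq w$. We start with $z_v=w$ and the identity. Given $x$, pick $y\in E(w)$ with $x\ll y\preceq z_x$. Compose a witness for $y\preceq z_x$ with $g_x$ to get a map $g$, and put $h(x)=g(y)$. Due to $x\ll y$, we can assign distinct children $y'$ of $y$ to the children $x'$ of $x$, with $y'\in I$ for $x'\in I$ and $x'\preceq y'$ otherwise. In the first case, put $z_{x'}=y'$ and let $g_{x'}$ be the restriction of $g$. In the second case, define $h$ on the branch at $x'$ by composing a witness for $x'\preceq y'$ with $g$. In both cases, $h$ maps the branch at $x'$ into the $g$-image of the branch at $y'$. So $h$ is injective and preserves infima, as needed for~\eqref{eq:criterion}.

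Next, consider an array of vertices with $x(X)\not\ll x(X^-)$ for all $X$, where each $C(x(X))$ is $\wqo$. On an infinite subset of the base, the same clause in the definition of $\ll$ fails for all $X$. Since $Q$ and $\omega+1$ are $\bqo$, it is the last one. Thus Lemma~\ref{lem:hall} shows that
\begin{equation}\label{eq:children}
\text{there is a bad array $G$ with $G(X)\in C(x(X))$.}
\end{equation}

Write $w<'v$ if $w$ lies in the branch at $v$ and we have $v\not\preceq w$. Call $v$ tame if $\{w\mid w<'v\}$ is $\wqo$. Descendants of tame vertices are tame, and $<'$ yields a partial ranking of $\preceq$ on the tame vertices.

Let us show that the tame vertices are $\bqo$. Here we let $I$ consist of all vertices $x'$ with a parent $x\preceq x'$. Then all elements of $E(v)$ are equivalent to $v$, and for $x\in E(v)$ we have $C(x)\subseteq\{w\mid w<'v\}$. Assume that there is a bad array of tame vertices. Let $Z$ compute it, together with the labelled trees, $Q$ and all relations that we have defined. Consider any constructible bad array $F$ of tame vertices, say of rank $\delta$. By~\eqref{eq:criterion}, there is a first vertex $x(X)\in E(F(X))$ such that $x(X)\not\ll y$ holds for all $y\in E(F(X^-))$. In particular we have $x(X)\not\ll x(X^-)$, so that~\eqref{eq:children} yields an improvement $G<'F$.

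This improvement is obtained from $F$ and $Z$ by arithmetical constructions and at most four applications of the clopen Ramsey theorem. Each colouring depends on $F(X),\ldots,F(X^{-3})$ only. The value $G(X)$ is determined by these values, by $\min X$, and by the finitely many values $F(\{m\}\cup X)$ with $m<\min X$. A shift raises the rank by at most one, and the rank of a finite union of trees is the maximum of their ranks. So all blocks in question have rank below $\delta+\omega$. By Lemma~\ref{lem:ramsey} we can take $G$ to be quick, against Proposition~\ref{prop:minimal}.

It remains to show that all vertices are tame. Assume otherwise, and now let $I$ be the set of vertices that are not tame. For $v\in I$, the set $E(v)$ is the intersection of $I$ with the branch at $v$. We claim that there is a $v\in I$ such that all $x,z\in E(v)$ admit a $y\in E(z)$ with $x\ll y$. If not, we find $z_0\in I$ and $x_i,z_{i+1}\in E(z_i)$ such that $x_i\not\ll y$ holds for all $y\in E(z_{i+1})$. This gives $x_i\not\ll x_j$ for $i<j$. The sets $C(x_i)$ consist of tame vertices and are thus $\wqo$. By~\eqref{eq:children} for $x(X)=x_{\min X}$, we get a bad array of tame vertices, which we have excluded. For $v$ as claimed, \eqref{eq:criterion} yields $v\preceq w$ for all $w\in E(v)$. Hence all $w<'v$ are tame. But then they form a $\wqo$, so that $v$ is tame after all.
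\end{proof}

\section{Minimal bad arrays over the usual base theory}

Let $\mathsf{MBA}$ be the statement that, for any partial ranking, each bad array lies pointwise above a bad array without improvement. In~\cite{FMPS} it is shown that $\mathsf{MBA}$ implies $\ACA$ over $\RCA$, and it is left open whether it implies more. We conclude with an answer, which adapts Marcone's argument for minimal bad sequences~\cite{Marcone96}.

\begin{proposition}[$\RCA$]
The principle $\mathsf{MBA}$ is equivalent to $\Pi^1_2$-comprehension.
\end{proposition}
\begin{proof}
The equivalence holds over $\ATR$ by~\cite{FPS}. So it suffices to derive $\PCA$ from $\ACA+\mathsf{MBA}$. By~\cite{Marcone96}, we need only show that any ill-founded tree $T\subseteq\N^{<\omega}$ has a leftmost path. Equip $T$ with the Kleene-Brouwer order. Put $\sigma<'\tau$ if $\sigma$ branches off to the left of $\tau$ and is not longer than $\tau$. This is a partial ranking, since the lengths stabilize along a descending sequence. Any path yields a bad array. So there is a bad array $F$ without improvement, given by a function $g$ on a block $B$.

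As the order is linear, we have $F(X)>F(X^-)$ for all $X$. Hence $g(s)>g(t)$ holds for $s,t\in B$ with $\max s<\min t$. Choose $s_i\in B$ with $\max s_i<\min s_{i+1}$. The descending sequence of the $g(s_i)$ converges to a path $f$. For each $n$, the extensions of $f\res n$ form an interval that contains almost all $g(s_i)$. It thus contains $g(t)$ whenever $\min t$ is large enough.

Suppose that a path $f'$ branches off to the left of $f$ below position $k$. Pick $v_0<v_1<\ldots$ in the base of $B$ such that $\min t\geq v_n$ entails $f\res(k+n)\sqsubseteq g(t)$. For $X\subseteq\{v_0,v_1,\ldots\}$ with minimum $v_n$, put $G(X)=f'\res(k+n)$. Then $G$ is an improvement of $F$. This contradiction shows that $f$ is leftmost.
\end{proof}

\end{document}
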